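\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,mdframed}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Ot}{\widetilde O}
\newcommand{\In}{\mathsf{In}}
\newcommand{\Out}{\mathsf{Out}}
\newcommand{\Rel}{\mathsf{Rel}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Peel}{\mathsf{Peel}}
\newcommand{\Solve}{\mathsf{Solve}}
\newcommand{\Split}{\mathsf{Split}}
\newcommand{\Rebuild}{\mathsf{Rebuild}}
\newcommand{\cP}{\mathcal P}
\newcommand{\E}{\mathbb E}
\newenvironment{algbox}[1]
{\begin{mdframed}\begin{center}\textbf{Algorithm #1}\end{center}}
{\end{mdframed}}

\title{$\Ot(1)$-Depth Parallel Reachability\\ Faster than Matrix Multiplication}
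\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Single-source reachability in a directed graph takes linear time sequentially, but the known algorithms of polylogarithmic depth need, in the worst case, as much work as a matrix multiplication. The best bound, due to Kogan and Parter, is $\Ot(T^{\omega/2})$, where $T\le n^2$ is the size of the transitive closure. With the recent bound $\omega\le 9/4$, this is $T^{9/8+o(1)}$.

We remove the dependence on $\omega$. For every constant $\varepsilon>0$, we give a randomized algorithm with $O(T^{1+\varepsilon})$ work and polylogarithmic depth. In particular, $O(n^{2+\varepsilon})$ work suffices on every digraph, which is almost linear on dense graphs. The algorithm is combinatorial and does not use fast matrix multiplication. For every $d\ge1$, we also obtain $\Ot(m+T/d^2)$ work with $d\cdot n^{o(1)}$ depth. This gives near-linear work and depth $n^{1+o(1)}/\sqrt m$, a bound previously known only under the assumption $\omega=2$.
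\end{abstract}

{\small\tableofcontents}

\section{Introduction}

In the \emph{single-source reachability} (SSR) problem we are given a digraph $G$ with $n$ vertices and $m$ edges, and must list the vertices reachable from a given source. Breadth-first search does this with linear work, but its depth can be as large as $n$. Repeated squaring of the adjacency matrix has polylogarithmic depth, but costs $\Ot(n^\omega)$ work, where $\omega$ is the exponent of matrix multiplication. The lack of a cheaper method at this depth is known as the \emph{transitive closure bottleneck}~\cite{KK90}.

Most progress has come from allowing polynomial depth. Ullman and Yannakakis~\cite{UY91} and Spencer~\cite{Spe97} gave the early work--depth tradeoffs. Fineman~\cite{Fin18} obtained near-linear work with depth $\Ot(n^{2/3})$, and Jambulapati, Liu, and Sidford~\cite{JLS19} lowered the depth to $n^{1/2+o(1)}$. The best depth known for near-linear work is
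\begin{equation}\label{eq:abgs}
(n^\omega/m)^{1/(2\omega-2)}\cdot n^{o(1)},
\end{equation}
due to Ashvinkumar, Bernstein, Probst Gutenberg, and Saranurak~\cite{ABGS26}. Hoppenworth, Li, Mahabadi, and Tarnawski~\cite{HLMT26} extended this bound to shortest paths. These near-linear algorithms build a \emph{shortcut}, a set of transitive-closure edges that reduces the diameter. Shortcuts of near-linear size cannot always reach subpolynomial diameter~\cite{Hes03}, even when they may use new vertices~\cite{BFHHS26}.

Kogan and Parter~\cite{KP26} recently returned to polylogarithmic depth. Writing $T=|TC(G)|$ for the number of reachable pairs, they solve SSR with $\Ot(T^{\omega/2})$ work. By the bound $\omega\le9/4$~\cite{Ope26}, this is $T^{9/8+o(1)}$, and without fast matrix multiplication it is $\Ot(T^{3/2})$. Their algorithm is faster than the known ways of computing a sparse transitive closure. When $T=\Theta(n^2)$, however, it costs as much as repeated squaring. The worst-case form of the bottleneck has therefore remained in place.

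\begin{question}\label{q:main}
Can SSR be solved on \textbf{every} digraph in polylogarithmic depth, with polynomially less work than the best algorithms for matrix multiplication?
\end{question}

We answer Question~\ref{q:main} affirmatively. Our algorithms are randomized and succeed with high probability.

\begin{theorem}[Reachability faster than matrix multiplication]\label{thm:main}
For every integer $1\le k\le\sqrt{\log n}$, SSR can be solved with
\[
T^{1+\frac1{2k}}\cdot(\log n)^{O(k)}\ \text{ work}\qquad\text{and}\qquad(\log n)^{O(k)}\ \text{ depth}.
\]
In particular, for every constant $\varepsilon>0$, SSR can be solved with $O(T^{1+\varepsilon})$ work and polylogarithmic depth.
\end{theorem}

Already $k=5$ gives $\Ot(T^{1.1})$ work, which is below $T^{9/8}$. Up to the factor $T^\varepsilon$, Theorem~\ref{thm:main} is the bound that~\cite{KP26} would give if $\omega$ were $2$. No exponent below $1$ is possible, since the input may have $\Omega(T)$ edges. As $T\le n^2$, the theorem also lowers the worst-case work at polylogarithmic depth from $n^{9/4+o(1)}$ to $O(n^{2+\varepsilon})$.

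\smallskip
\noindent\textbf{Larger Depth.}
Our second result removes $\omega$ from the tradeoff~\eqref{eq:abgs} and makes it sensitive to $T$.

\begin{theorem}\label{thm:tradeoff}
For every $d\ge1$, SSR can be solved with $\Ot(m+T/d^2)$ work and $d\cdot n^{o(1)}$ depth. In particular, it can be solved
\begin{enumerate}
\item with $\Ot(T)$ work and $n^{o(1)}$ depth, and
\item with $\Ot(m)$ work and $n^{1+o(1)}/\sqrt m$ depth.
\end{enumerate}
\end{theorem}

For $\omega=9/4$, the depth in~\eqref{eq:abgs} is $n^{0.9+o(1)}/m^{0.4}$. The second item improves on it polynomially whenever $m\ge n^{1+\Omega(1)}$. On dense graphs, the depth of a near-linear-work algorithm drops from $n^{0.1+o(1)}$ to $n^{o(1)}$. The bounds of both theorems also hold for computing the strongly connected components (SCCs) in topological order.

The results have two limits. We do not obtain $\Ot(T)$ work and polylogarithmic depth simultaneously, and we do not improve the $n^{1/2+o(1)}$ depth for near-linear work when $m=\Ot(n)$ and $T=\Theta(n^2)$. Note also that our algorithms output no explicit shortcut, so they do not replace the shortcut constructions of~\cite{KP26,ABGS26}.

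\subsection{Preliminaries}\label{sec:prelim}

We use the work--depth model. Apart from Chernoff--Hoeffding bounds and standard parallel primitives such as sorting and prefix sums, the proofs are self-contained.

\smallskip
\noindent\textbf{Graph Notation.}
Digraphs are simple and every vertex reaches itself. We let $m=|V|+|E|$, so that $n\le m\le T\le n^2$. The reverse of $G$ is $G^{\mathsf R}$, and its diameter is its largest finite distance. For $X\subseteq V$, let $\Out_G(X)$ be the set of vertices reachable from $X$, and let $\In_G(X)$ be the set of vertices that reach $X$. The members of $\Out_G(v)$ and $\In_G(v)$ are the \emph{successors} and \emph{predecessors} of $v$. An SSR instance is a pair $(G,X)$, with any number of sources, and its answer is $\Out_G(X)$.

A set $U$ is \emph{successor-closed} if $\Out_G(U)=U$. It is \emph{convex} if it contains every path that starts and ends in $U$. A \emph{convex partition} $\cP$ is a partition of $V$ into convex sets, and $G_\cP$ is the spanning subgraph that keeps only the edges inside parts.

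A \emph{sorted DAG} is a DAG given together with a topological order. Its subgraphs and its reverse are again sorted DAGs. Its \emph{halves} are the first $\lceil n/2\rceil$ and the last $\lfloor n/2\rfloor$ vertices. Halving repeatedly, down to single vertices, gives the \emph{interval tree}.

\smallskip
\noindent\textbf{Logarithms and Probabilities.}
Since we recurse on small graphs, from now on $N$ is the number of vertices of the original input, assumed large, while $n\le N$ and $m$ refer to the graph at hand. Put
\[
\ell=\lfloor\log_2N\rfloor+1\qquad\text{and}\qquad\lambda=c\,\ell,
\]
where $c$ is a large absolute integer constant. The notation $\Ot(\cdot)$ hides a factor $(\log N)^{O(1)}$ whose exponent is absolute. In particular, this factor does not depend on $k$ or $d$.

Every randomized step uses fresh random bits. We write \emph{w.h.p.} for an event that fails with probability at most $N^{-10}$, conditioned on the earlier steps. Correctness, work and depth are analyzed assuming that all such events occur. Such a run has at most $N^4$ operations, so a single union bound covers all steps at all levels of recursion. Increasing $c$ gives any inverse-polynomial error probability.

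We will often propagate minimum labels, as in Cohen's size-estimation framework~\cite{Coh97}. This reduces to SSR by a standard binary search.

\begin{lemma}\label{lem:minlabel}
Given labels $\pi:V\to\{1,\dots,N\}\cup\{\infty\}$, the values $\mu(v)=\min\{\pi(u):u\in\In_G(v)\}$ can be computed with $O(\log N)$ SSR calls, plus $\Ot(m)$ work and $\Ot(1)$ depth. Each call is on a graph $G_\cP$ for a convex partition $\cP$.
\end{lemma}
\begin{proof}
Encode $\infty$ as $N+1$ and determine $\mu$ bit by bit, starting with the most significant. Let $\sigma(v)$ be the prefix of $\mu(v)$ found so far. Since $\mu$ never increases along a path, the level sets of $\sigma$ form a convex partition $\cP$. Let $X$ be the set of vertices $u$ such that $\pi(u)$ begins with $\sigma(u)0$. We claim that the next bit of $\mu(v)$ is $0$ exactly when $v\in\Out_{G_\cP}(X)$.

If some $u\in X$ reaches $v$ in $G_\cP$, then $\sigma(u)=\sigma(v)$ and $\mu(v)\le\pi(u)$, so the bit is $0$. Conversely, suppose that the bit is $0$, and choose $u\in\In_G(v)$ with $\pi(u)=\mu(v)$. Then $\mu$ is constant on every $u$-$v$ path. Hence $u\in X$ and such a path lies in $G_\cP$.
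\end{proof}

\subsection{Our Approach}

\subsubsection{Polylogarithmic Depth}

Suppose first that $G$ is a sorted DAG. We explain how to lower the elementary $\Ot(n^3)$ bound to $\Ot(n^{2.5})$. Let $\Delta=\sqrt n$, and let $S$ be a random set of $\Ot(n/\Delta)$ vertices. Assume for the moment that we have \emph{tables} listing the predecessors and successors of each vertex of $S$. Consider a query that asks for $R=\Out(X)$.

\smallskip
\noindent\textbf{Idea 1: Sampling Makes the Rest of the Answer Sparse.}
The tables tell us which samples lie in $R$. Report all their successors and delete them from the graph. A surviving vertex of $R$ has no sampled predecessor in $R$, so w.h.p. it has at most $\Delta$ predecessors in $R$. Thus the unreported part of $R$ has a sparse transitive closure. The remaining graph may still have $\Omega(n^2)$ reachable pairs, and we do not know which of its vertices form the sparse part.

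\smallskip
\noindent\textbf{Idea 2: A Sparse Answer Can Be Found by Peeling.}
Every successor of a vertex of $R$ is again in $R$. By double counting, at least half of the surviving vertices of $R$ have at most $2\Delta$ successors \emph{in the whole remaining graph}. This condition does not refer to $R$. We can therefore peel off all vertices that satisfy it, and repeat. After $O(\log n)$ steps all of $R$ has been peeled, however dense the rest of the graph is. Each peeling step reduces to SSR on clusters of $O(\Delta)$ vertices, and repeated squaring handles all clusters with $\Ot(n\Delta^2)$ work. Hence a query takes $\Ot(n^2)$ work and polylogarithmic depth.

\smallskip
\noindent\textbf{Idea 3: The Queries Build Their Own Tables.}
Given tables for the two halves of $G$, one query per sample yields the tables for $G$. So the tables can be built along the interval tree, with $\Ot(n/\Delta)$ queries at each level, for a total of $\Ot(n^{2.5})$ work.

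\smallskip
The clusters need only SSR, and not their transitive closure. We may therefore solve them with the new algorithm and rebalance $\Delta$. In this way an algorithm with exponent $2+1/k$ yields one with exponent $2+1/(k+1)$, at the price of a polylogarithmic factor. Two further reductions remove the need for a topological order and replace $n^2$ by $T$.

Several ingredients have precedents. Searching from sampled vertices goes back to~\cite{UY91}, and Fineman~\cite{Fin24} uses sampling to reduce the number of vertices between pairs in his work on negative-weight shortest paths. Spencer~\cite{Spe97} exploits vertices with few successors. Peeling closed sets by their degrees in the transitive closure, and covering them by small clusters, is the method of Kogan and Parter~\cite{KP26}. Our reduction to sorted DAGs uses a directed low-diameter decomposition~\cite{BNW22,ABC24} with the random ordering of~\cite{CKR05}. Haeupler, Jiang, and Saranurak~\cite{HJS26a,HJS26b} gave related reductions to shallow graphs and to DAGs. What is new here is that the graph being peeled depends on the query, together with the recursion that this makes possible.

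\subsubsection{Larger Depth}

The pivot recursion of~\cite{JLS19}, as analyzed in~\cite{ABGS26}, cuts a path into about $d$ pieces that can be handled inside clusters of about $n/d^2$ vertices. In~\cite{ABGS26} the transitive closures of the small subproblems are computed, and this is where $\omega$ enters. Following the streaming algorithm of~\cite{HLMT26}, we leave these closures implicit and search inside the clusters on demand. A cluster may be entered many times. We combine peeling with the edge-truncation idea of~\cite{HLMT26} to show that all searches in a cluster together take almost quadratic work, and that each has subpolynomial depth.

\section{Reachability in Polylogarithmic Depth}\label{sec:polylog}

In this section we prove Theorem~\ref{thm:main}. All graphs in Sections~\ref{sec:peel} and~\ref{sec:boost} are sorted DAGs.

\subsection{Peeling Vertices with Few Successors}\label{sec:peel}

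The following terminology separates the cost of the small SSR instances from the rest of an algorithm.

\begin{definition}[Local Algorithms]
Let $\Delta\ge1$ be an integer. A \emph{$\Delta$-round} on $G$ is a batch of SSR instances, solved in parallel, on subgraphs of $G$ or $G^{\mathsf R}$. Each instance has at most $8\Delta$ vertices, and each vertex of $G$ occurs in $\Ot(1)$ instances. An algorithm is \emph{$\Delta$-local} if it uses $\Ot(1)$ $\Delta$-rounds, and otherwise only $\Ot(m)$ work and $\Ot(1)$ depth.
\end{definition}

\begin{observation}\label{obs:cost}
Suppose that SSR on sorted DAGs can be solved with $\Ot(m)+\rho n^{2+\alpha}$ work and depth $D\ge1$, where $0\le\alpha\le1$. Then a $\Delta$-local algorithm runs with $\Ot(m+\rho n\min\{n,\Delta\}^{1+\alpha})$ work and $\Ot(D)$ depth.
\end{observation}
\begin{proof}
The instances of one round have $\Ot(n)$ vertices and $\Ot(m)$ edges in total, and each has at most $8\min\{n,\Delta\}$ vertices.
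\end{proof}

\begin{definition}[Covers]
A \emph{$(\Delta,q)$-cover} of $G$ is a family of vertex sets, called \emph{clusters}, such that:
\begin{enumerate}
\item each cluster has at most $8\Delta$ vertices, and each vertex is in at most $\lambda$ clusters;
\item every path of $G$ can be cut into at most $q$ consecutive vertex-disjoint subpaths, each contained in a cluster.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:cover}
Given a $(\Delta,q)$-cover of $G$ with $q=\Ot(1)$, SSR in any subgraph $G'$ of $G$ or $G^{\mathsf R}$ has a $\Delta$-local algorithm.
\end{lemma}
\begin{proof}
Start with $Y=X$ and repeat the following $q$ times. In one $\Delta$-round, add to $Y$ the set $\Out_{G'[C]}(Y\cap C)$ for every cluster $C$. Then add all out-neighbors of $Y$ in $G'$. Only vertices reachable from $X$ are added. Cut any path of $G'$ that starts in $X$ as in the definition. After $i$ repetitions, $Y$ contains its first $i$ subpaths and the first vertex of the next one.
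\end{proof}

\begin{theorem}\label{thm:peel}
There is a $\Delta$-local algorithm $\Peel(G,\Delta)$ that w.h.p. returns a successor-closed set $L\subseteq V$, containing every vertex with at most $\Delta$ successors, together with a $(\Delta,\ell)$-cover of $G[L]$.
\end{theorem}

\begin{algbox}{$\Peel(G,\Delta)$}
\begin{enumerate}
\item If $|V|=1$, return $L=V$ and the single cluster $V$. Otherwise run $\Peel$ in parallel on the subgraphs induced by the two halves. Let $U$ be the union of the two returned sets.
\item Let $Z$ be the set of vertices of $U$ that have an out-neighbor outside $U$. Compute $U'=U\setminus\In_{G[U]}(Z)$.
\item For $i=1,\dots,\lambda$, sample $Z_i\subseteq U'$ by taking each vertex with probability $1/(4\Delta)$. Let $L$ be the set of vertices of $U'$ that lie in at most $\lambda/2$ of the sets $\In_{G[U']}(Z_i)$.
\item For $i=1,\dots,\lambda$, draw a random bijection $\pi_i:L\to\{1,\dots,|L|\}$, and compute $\mu_i(v)=\min\{\pi_i(u):u\in\In_{G[L]}(v)\}$ for all $v\in L$.
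\item Return $L$. The clusters are the level sets of $\mu_1,\dots,\mu_\lambda$.
\end{enumerate}
\end{algbox}

\begin{proof}[Proof of Theorem~\ref{thm:peel}]
\textbf{Correctness.} We use induction on the interval tree. By Step~2, $U'=\{v:\Out_G(v)\subseteq U\}$, which is successor-closed in $G$. If $v$ has at most $\Delta$ successors, then each of these successors has at most $\Delta$ successors in its own half, and so belongs to $U$. Hence $v\in U'$.

A vertex $v\in U'$ lies in $\In_{G[U']}(Z_i)$ exactly when $Z_i$ meets $\Out_G(v)$. This has probability at most $1/4$ if $|\Out_G(v)|\le\Delta$, and at least $1-e^{-2}>3/4$ if $|\Out_G(v)|>8\Delta$. By Hoeffding's bound, w.h.p. $L$ contains all vertices of the first kind and none of the second. If $v\in L$ reaches $w$, then $\Out_G(w)\subseteq\Out_G(v)$, so $w\in L$. Thus $L$ is successor-closed.

The level set of $\mu_i$ with value $\pi_i(u)$ is contained in $\Out_G(u)$, and so has at most $8\Delta$ vertices. Each vertex is in $\lambda$ clusters. It remains to cut paths. Write $I(v)=\In_{G[L]}(v)$. If $u$ reaches $v$ in $G[L]$ and $|I(v)|<2|I(u)|$, then
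\[
\Pr[\mu_i(u)=\mu_i(v)]=|I(u)|/|I(v)|>1/2 .
\]
So w.h.p., for every such pair, some $i$ has $\mu_i(u)=\mu_i(v)$. Since $\mu_i$ is monotone along paths, \emph{every} $u$-$v$ path then lies in one cluster. Along any path of $G[L]$, the quantity $\lfloor\log_2|I(v)|\rfloor$ is nondecreasing and takes at most $\ell$ values. Cutting the path where this quantity changes gives at most $\ell$ subpaths, each contained in a cluster.

\smallskip
\noindent\textbf{Work and Depth.} A path moves from one half to the other at most once. Hence the two recursively computed covers together form a $(\Delta,2\ell)$-cover of $G[U]$. By Lemma~\ref{lem:minlabel}, Steps~2--4 need $\Ot(1)$ SSR calls on subgraphs of $G[U]$ or its reverse. By Lemma~\ref{lem:cover}, these calls are $\Delta$-local. The interval tree has $O(\log N)$ levels. The intervals of one level are disjoint, so their rounds can be merged.
\end{proof}

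\subsection{Sorted DAGs with $n^{2+\varepsilon}$ Work}\label{sec:boost}

The next lemma is the main step. Its hypothesis concerns only the answer, and nothing is assumed about the unreachable part of the graph.

\begin{lemma}\label{lem:sparse}
There is a $2\Delta$-local algorithm that w.h.p. computes $R=\Out_G(X)$, provided that $|\In_G(z)\cap R|\le\Delta$ for every $z\in R$.
\end{lemma}
\begin{proof}
Let $W_0=V$. For $j=0,\dots,\ell-1$, let $L_j$ be the set returned by $\Peel(G[W_j],2\Delta)$, and put $W_{j+1}=W_j\setminus L_j$.

Write $R_j=R\cap W_j$. If $y\in R_j$, then $\Out_{G[W_j]}(y)\subseteq R_j$. Counting reachable pairs in two ways gives
\[
\sum_{y\in R_j}|\Out_{G[W_j]}(y)|\ \le\ \sum_{z\in R_j}|\In_G(z)\cap R|\ \le\ \Delta|R_j| .
\]
By Theorem~\ref{thm:peel}, every vertex of $R_{j+1}$ contributes more than $2\Delta$ to the left side. Hence $|R_{j+1}|\le|R_j|/2$. Since $2^\ell>N$, the set $R_\ell$ is empty. Thus $R$ is contained in $U=L_0\cup\dots\cup L_{\ell-1}$, and $R=\Out_{G[U]}(X)$.

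No edge leads from $L_j$ to $W_{j+1}$, so a path of $G[U]$ visits the sets $L_j$ in decreasing order of $j$. Their covers therefore form a $(2\Delta,\ell^2)$-cover of $G[U]$, and Lemma~\ref{lem:cover} computes $R$.
\end{proof}

\begin{definition}[Tables and Hitting Sets]
The \emph{tables} of $S\subseteq V$ in $G$ are the sets $\In_G(s)$ and $\Out_G(s)$ for $s\in S$. We say that $S$ \emph{$\Delta$-hits} the instance $(G,X)$ if, for every vertex $z$, the set $\Out_G(X)\cap\In_G(z)$ either meets $S$ or has at most $\Delta$ vertices.
\end{definition}

\begin{lemma}\label{lem:query}
Suppose that $S$ $\Delta$-hits $(G,X)$ and that its tables are given. Then $\Out_G(X)$ can be computed with $O(n^2)$ work and $\Ot(1)$ depth, followed by a $2\Delta$-local algorithm on a subgraph of $G$.
\end{lemma}
\begin{proof}
Let $R=\Out_G(X)$. A vertex $s\in S$ is in $R$ exactly when $\In_G(s)$ meets $X$. So the tables give $H=\Out_G(S\cap R)\subseteq R$ with $O(n^2)$ work. Since $H$ is successor-closed, a path that ends outside $H$ avoids $H$. Therefore
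\[
R\setminus H=\Out_{G-H}(X\setminus H).
\]
For $z\in R\setminus H$, the set $R\cap\In_G(z)$ contains no vertex of $S$, and so has at most $\Delta$ vertices. Thus Lemma~\ref{lem:sparse} applies to the instance $(G-H,X\setminus H)$.
\end{proof}

An \emph{$(\alpha,\beta)$-solver}, where $0<\alpha\le1\le\beta$, is an algorithm that solves SSR on every sorted DAG with $n\le N$ vertices using at most $\beta n^{2+\alpha}$ work and depth at most $\beta$.

\begin{theorem}\label{thm:boost}
There is an absolute constant $C$ such that every $(\alpha,\beta)$-solver yields an $\bigl(\frac{\alpha}{1+\alpha},\,\beta\log^CN\bigr)$-solver.
\end{theorem}

We first describe the queries that merge tables. Let $I$ be a node of the interval tree, with first half $I_1$ and second half $I_2$. For every $v\in I$, define an instance $(G_{I,v},X_{I,v})$ as follows.

If $v\in I_1$, let $G_{I,v}=G[I_2]$, and let $X_{I,v}$ be the set of vertices of $I_2$ that have an in-neighbor in $\Out_{G[I_1]}(v)$. No edge goes from $I_2$ to $I_1$, so
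\begin{equation}\label{eq:merge}
\In_{G[I]}(v)=\In_{G[I_1]}(v),\qquad
\Out_{G[I]}(v)=\Out_{G[I_1]}(v)\cup\Out_{G_{I,v}}(X_{I,v}).
\end{equation}
If $v\in I_2$, use the same definition in $G^{\mathsf R}$. That is, $G_{I,v}=G[I_1]^{\mathsf R}$, and $X_{I,v}$ is the set of vertices of $I_1$ that have an out-neighbor in $\In_{G[I_2]}(v)$. The mirror image of~\eqref{eq:merge} then holds.

\begin{algbox}{$\Solve(G,X)$}
All local algorithms below use the given $(\alpha,\beta)$-solver for their rounds.
\begin{enumerate}
\item Set $\Delta=\lceil n^{1/(1+\alpha)}\rceil$. Put each vertex in $S$ with probability $\min\{1,\lambda/\Delta\}$.
\item Process the interval tree from the leaves to the root, computing the tables of $S\cap I$ in $G[I]$ for each node $I$. The tables of a leaf are trivial. At each higher level, for all internal nodes $I$ and all $s\in S\cap I$ in parallel:
\begin{enumerate}
\item compute $X_{I,s}$ from the tables of the half containing $s$;
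\item solve $(G_{I,s},X_{I,s})$ by Lemma~\ref{lem:query}, using the tables of the other half;
\item obtain $\In_{G[I]}(s)$ and $\Out_{G[I]}(s)$ from~\eqref{eq:merge} or its mirror image.
\end{enumerate}
\item Solve $(G,X)$ by Lemma~\ref{lem:query}, using the tables of the root.
\end{enumerate}
\end{algbox}

\begin{proof}[Proof of Theorem~\ref{thm:boost}]
\textbf{Correctness.} Consider the instance $(G,X)$ and the instances $(G_{I,v},X_{I,v})$ for \emph{all} $I$ and $v\in I$. There are $O(n\log N)$ of them, and they are determined by the input, independently of $S$. Each of them requires $S$ to meet at most $n$ fixed sets of size greater than $\Delta$. One such set is missed with probability at most $e^{-\lambda}$. So w.h.p. every one of these instances is $\Delta$-hit by the samples that lie in its graph. The tables of a reversed graph are the original tables with the roles of $\In$ and $\Out$ exchanged. By induction on the tree, all applications of Lemma~\ref{lem:query} are valid and all tables are correct.

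\smallskip
\noindent\textbf{Work and Depth.} We have $\Delta\le n$, so w.h.p. $|S|\le2\lambda n/\Delta=\Ot(n^{\alpha/(1+\alpha)})$. By Observation~\ref{obs:cost}, one application of Lemma~\ref{lem:query} takes $\Ot(\beta)$ depth and
\[
\Ot(n^2+\beta n\Delta^{1+\alpha})=\Ot(\beta n^2)
\]
work. This also covers Steps~2(a) and~2(c). Each of the $O(\log N)$ levels makes at most $|S|$ applications in parallel. The total work is $\Ot(\beta n^{2+\alpha/(1+\alpha)})$, and the depth is $\Ot(\beta)$.
\end{proof}

\begin{corollary}\label{cor:dag}
For every integer $1\le k\le\sqrt{\log N}$, there is a $\bigl(1/k,(\log N)^{O(k)}\bigr)$-solver.
\end{corollary}
\begin{proof}
Repeated squaring with the elementary Boolean matrix product is a $(1,\Ot(1))$-solver. Theorem~\ref{thm:boost} turns $\alpha=1/j$ into $\alpha=1/(j+1)$. Apply it $k-1$ times.
\end{proof}

\subsection{General Digraphs}

We now remove the assumption that a topological order is given, losing only polylogarithmic factors.

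\begin{lemma}\label{lem:sort}
The SCCs of a digraph $G$, in topological order, can be computed w.h.p. with $\Ot(m)$ work, $\Ot(1)$ depth, and $\Ot(1)$ SSR calls on sorted DAGs. Each of these DAGs has size at most $m$ and at most $T=|TC(G)|$ reachable pairs.
\end{lemma}

The algorithm maintains an ordered partition of $V$ in which every part lies inside an SCC. It starts with singletons in any order. An edge is \emph{backward} if it leads to an earlier part. We run $\lambda$ phases, each of which removes every backward edge with constant probability and creates no new one.

In a phase, let $F$ be the graph obtained by contracting the parts. Give its backward edges length $1$ and its other edges length $0$. The edges of length $0$ form a sorted DAG $F_0$. For $U\subseteq V(F)$, write $\dist_U$ for the distance in $F[U]$. Put $r^*=12\ell^2$. The new ordered partition is the output of $\Split(V(F))$, with the contractions undone.

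\begin{algbox}{$\Split(U)$}
\begin{enumerate}
\item If $|U|=1$, return $U$ as a single part.
\item Sample $\lambda$ vertices of $U$ uniformly and independently. Call $w\in U$ \emph{out-light} if at most $5\lambda/8$ of the samples $z$ satisfy $\dist_U(w,z)\le r^*$. Define \emph{in-light} in the same way with $\dist_U(z,w)$.
\item Draw a uniform $r\in\{0,\dots,r^*-1\}$ and a random bijection $\pi:U\to\{1,\dots,|U|\}$. With $\min\emptyset=\infty$, compute for every $v\in U$
\begin{align*}
a(v)&=\min\{\pi(w):w\text{ is out-light and }\dist_U(w,v)\le r\},\\
b(v)&=\min\{\pi(w):w\text{ is in-light and }\dist_U(v,w)\le r\}.
\end{align*}
\item Group $U$ into classes by the pair $(a,b)$. Order the classes by decreasing $a$, breaking ties by increasing $b$.
\item Keep the class $(\infty,\infty)$, if it exists, as one part. Replace every other class $U'$ by the ordered partition $\Split(U')$.
\end{enumerate}
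\end{algbox}

\begin{proof}[Proof of Lemma~\ref{lem:sort}]
\textbf{Correctness.} By Hoeffding's bound, w.h.p. the out-ball of radius $r^*$ in $F[U]$ has at most $3|U|/4$ vertices for every out-light center, and more than $|U|/2$ vertices for every other center. The same holds for in-balls.

Let $u,v$ be in the class $(\infty,\infty)$. Neither is out-light or in-light, since each is at distance $0$ from itself. So the out-ball of $u$ meets the in-ball of $v$, and $u$ reaches $v$. This class therefore lies inside one SCC. Every other class lies in the ball of a light vertex, and has at most $3|U|/4$ vertices. Hence Steps~2--5 are executed on at most $\lceil\log_{4/3}N\rceil\le3\ell$ levels of the recursion.

An edge $(u,v)$ of $F$ can be backward in the output only if some call containing both endpoints has $a(v)>a(u)$ or $b(u)>b(v)$. Neither can happen for an edge of length $0$. Suppose that the edge has length $1$ and $a(v)>a(u)$. The vertex $w$ with $\pi(w)=a(u)$ then satisfies $\dist_U(w,u)\le r<\dist_U(w,v)$, which forces $\dist_U(w,u)=r$. Let $n_r$ be the number of out-light vertices $w'$ with $\dist_U(w',u)\le r$, and let $n_{-1}=0$. Given $r$ with $n_r>0$, the first of these vertices under $\pi$ is at distance exactly $r$ with probability
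\[
\frac{n_r-n_{r-1}}{n_r}\ \le\ \sum_{i=n_{r-1}+1}^{n_r}\frac1i .
\]
Averaging over $r$ gives $\Pr[a(v)>a(u)]\le(1+\ln N)/r^*\le\ell/r^*$. The same bound holds for $b(u)>b(v)$. Summing over $3\ell$ levels, the probability that the ball estimates are correct and the edge stays backward is at most $6\ell^2/r^*=1/2$.

After $\lambda$ phases, w.h.p. no edge is backward. An SCC that meets two parts would contain a backward edge. So the parts are exactly the SCCs, in topological order.

\smallskip
\noindent\textbf{Work and Depth.} Steps~2 and~3 consist of $O(\lambda)$ tasks of the following form, in $F[U]$ or its reverse: given labels and a radius $r\le r^*$, find for each $v$ the minimum label within distance $r$. For $r=0$, this is Lemma~\ref{lem:minlabel} in $F_0[U]$. To pass from $r$ to $r+1$, let each vertex take the minimum of its own value and the values of its in-neighbors along edges of length $1$, and then apply Lemma~\ref{lem:minlabel} in $F_0[U]$ again.

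The sets $U$ on one recursion level are disjoint, so their calls merge into single calls on subgraphs of $F_0$ or $F_0^{\mathsf R}$. There are $\Ot(1)$ calls in total. Since only mutually reachable vertices were contracted, $|TC(F)|\le T$, and the same bound holds for every graph on which we make a call.
\end{proof}

To pass from $n^2$ to $T$, we peel with geometrically spaced thresholds, in the manner of~\cite{KP26}.

\begin{lemma}\label{lem:transfer}
Suppose that SSR on sorted DAGs can be solved with $\Ot(m)+\rho n^{2+\alpha}$ work and depth $D\ge1$, where $0\le\alpha\le1$. Then on general digraphs, SSR and the SCCs in topological order can be computed with $\Ot(m+\rho T^{1+\alpha/2})$ work and $\Ot(D)$ depth.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:sort}, and one more call on the graph of SCCs, it suffices to prove the bound for SSR on a sorted DAG $G$.

Let $W_0=V$. For $j=0,\dots,\ell$, let $L_j$ be the set returned by $\Peel(G[W_j],2^j)$, and put $W_{j+1}=W_j\setminus L_j$. As $2^\ell>N$, the sets $L_j$ partition $V$. Edges leaving $L_j$ enter only sets $L_i$ with $i<j$. We can thus find $\Out_G(X)$ by processing $L_\ell,\dots,L_0$ in this order. In $G[L_j]$ we apply Lemma~\ref{lem:cover}, taking as sources the vertices of $L_j$ that are in $X$ or have an in-neighbor already found.

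Every vertex of $W_j$ has more than $2^{j-1}$ successors in $G$, so $2^j|W_j|\le2T$. It follows that $\min\{|W_j|,2^j\}\le\sqrt{2T}$. Apart from a scan of the edges, the computation for index $j$ is $2^j$-local on $G[W_j]$. By Observation~\ref{obs:cost}, it has depth $\Ot(D)$ and work
\[
\Ot\bigl(m+\rho\,|W_j|\,2^j\cdot(2T)^{\alpha/2}\bigr)=\Ot\bigl(m+\rho T^{1+\alpha/2}\bigr).
\]
There are $\ell+1$ indices. The algorithm does not need to know $T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:transfer} to the solver of Corollary~\ref{cor:dag}, with $\alpha=1/k$ and $\rho=D=(\log N)^{O(k)}$, and use $m\le T$. For the last assertion choose a constant $k>1/(2\varepsilon)$. The logarithmic factors in the work are absorbed because $N\le T$.
\end{proof}

\section{Reachability in Depth $d\cdot n^{o(1)}$}\label{sec:tradeoff}

In this section we prove Theorem~\ref{thm:tradeoff}. In view of Lemma~\ref{lem:transfer}, all graphs are sorted DAGs. Take $k=\lfloor\sqrt{\log N/\log\log N}\rfloor$ in Corollary~\ref{cor:dag}. This solves SSR with work $\gamma n^2$ and depth $\gamma$, where
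\[
\gamma=N^{1/k}(\log N)^{O(k)}=N^{o(1)} .
\]
By Observation~\ref{obs:cost}, every $\Delta$-local algorithm now runs with $\Ot(m+\gamma n\Delta)$ work and $\Ot(\gamma)$ depth.

\subsection{Searching with an Implicit Shortcut}

We first show that the sources can arrive in batches at little extra cost. The truncation of adjacency lists, with a doubling threshold, is taken from~\cite{HLMT26}.

\begin{lemma}\label{lem:incremental}
Let $F$ be a sorted DAG on $n$ vertices, and let nonempty sets $X_1,X_2,\dots$ arrive one at a time. On the arrival of $X_i$, we can report
\[
R_i=\Out_F(X_i)\setminus\Out_F(X_1\cup\dots\cup X_{i-1})
\]
in $\Ot(\gamma)$ depth. The total work is $\Ot(\gamma n^2+\sum_i|X_i|)$.
\end{lemma}
\begin{proof}
Let $Y$ be the set of vertices reported so far. It is successor-closed, so $R_i=\Out_{F-Y}(X_i\setminus Y)$. For each vertex we keep a fixed balanced binary tree over its outgoing edges. Each node of the tree counts the edges below it that do not enter $Y$. When vertices join $Y$, their incoming edges are removed from these counts in parallel. This takes $\Ot(n^2)$ work overall, and lets us extract $\tau$ remaining edges of a vertex with $\Ot(\tau)$ work and $\Ot(1)$ depth.

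If $X_i\subseteq Y$, report nothing. Otherwise try $\tau=1,2,4,\dots$ in turn. Form $F_\tau$ from $F-Y$ by keeping $\tau$ outgoing edges at each vertex, or all of them if there are fewer. Let $L$ be the set returned by $\Peel(F_\tau,\tau)$. If $X_i\setminus Y\subseteq L$, compute $R=\Out_{F_\tau}(X_i\setminus Y)\subseteq L$ by Lemma~\ref{lem:cover}. Accept $R$ if all its vertices kept all their outgoing edges of $F-Y$.

An accepted set is successor-closed in $F-Y$, and hence equals $R_i$. Once $\tau\ge|R_i|$, every vertex of $R_i$ has at most $\tau$ successors in $F-Y$. It then keeps all its edges and belongs to $L$, so the attempt is accepted. The last threshold tried is thus less than $2|R_i|$. An attempt takes $\Ot(\gamma n\tau)$ work and $\Ot(\gamma)$ depth, and $\sum_i|R_i|\le n$.
\end{proof}

The next definition is a slight variant of one in~\cite{HLMT26}.

\begin{definition}[Implicit Shortcuts]
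Let $x\ge0$ be an integer. An \emph{$(h,x)$-implicit shortcut} of $G$ consists of a set $E^+\subseteq TC(G)$ of $\Ot(n)$ edges and a family of clusters of size $\Ot(x)$, with no clusters if $x=0$. Each vertex must lie in $\Ot(1)$ clusters, and the graph
\[
G^+=G\cup E^+\cup\bigcup_{C}TC(G[C])
\]
must have diameter at most $h$. The closures $TC(G[C])$ are not stored.
\end{definition}

\begin{lemma}\label{lem:implicit}
Suppose that an $(h,x)$-implicit shortcut of $G$ is given, with $h\ge1$, and let $\cP$ be a convex partition. Then SSR and minimum labels in $G_\cP$, or in its reverse, can be computed with $\Ot(m+\gamma nx)$ work and $\Ot(\gamma h)$ depth.
\end{lemma}
\begin{proof}
Consider SSR in $G$ itself. We run breadth-first search in $G^+$, with one copy of Lemma~\ref{lem:incremental} for each graph $G[C]$. In each step, the frontier vertices scan their outgoing edges in $G\cup E^+$. Every cluster that meets the frontier receives this intersection as a batch. The vertices obtained in either way, if not seen before, form the next frontier.

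A vertex that the frontier reaches inside $G[C]$ is reported by $C$ either now or earlier. The simulation is therefore exact, and ends after at most $h+1$ steps. Each vertex is in the frontier at most once, and $\sum_C|C|^2=\Ot(nx)$. This gives the claimed bounds.

For a convex partition $\cP$, keep the edges of $E^+$ that lie inside parts, and split the clusters along the parts. If $u$ and $v$ are in the same part, then every $u$-$v$ path of $G^+$ expands into a $u$-$v$ path of $G$, which stays in that part. So we obtain an $(h,x)$-implicit shortcut of $G_\cP$. Reversing it gives one for the reverse graph. Finally, Lemma~\ref{lem:minlabel} makes its calls only on restrictions of its input graph to convex partitions, and for these we restrict the shortcut once more.
\end{proof}

\subsection{Constructing the Implicit Shortcut}

The construction is the pivot recursion of~\cite{JLS19}, stopped early and analyzed with the square-root potential of~\cite{ABGS26}. We give a full proof for the version we need. Let $t=O(\log N/\log\log N)$ be the least integer with $\lambda^t\ge N$, and put
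\[
p_j=\frac{\lambda^{j-t}}{x+1}\quad(0\le j\le t),\qquad
\kappa=t\lambda\,6^{t/2}\sqrt{\frac n{x+1}},\qquad
h(n,x)=(2\ell+1)(1+2\kappa).
\]
Note that $6^{t/2}=N^{o(1)}$.

\begin{lemma}\label{lem:rebuild}
Given an $(h',x)$-implicit shortcut of $G$ with $h'\ge1$, Algorithm $\Rebuild$ w.h.p. computes an $(h(n,x),x)$-implicit shortcut with $\Ot(m+\gamma nx)$ work and $\Ot(\gamma h')$ depth. The output has at most $4t\lambda^3n$ edges, clusters of size at most $16\lambda x$, and at most $\lambda^2$ clusters at each vertex, whatever the input shortcut is.
\end{lemma}

\begin{algbox}{$\Rebuild(G,x)$}
Return the union of the edges and clusters produced by $\lambda$ independent runs of the following.
\begin{enumerate}
\item Set $\cP_0=\{V\}$. For $j=1,\dots,t$:
\begin{enumerate}
\item Make each vertex a \emph{pivot} of level $j$ with probability $p_j$.
\item For every $v$, list the set $A_j(v)$ of pivots that reach $v$, and the set $B_j(v)$ of pivots that $v$ reaches, in $G_{\cP_{j-1}}$.
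\item Add to $E^+$ the edges from $A_j(v)$ to $v$ and from $v$ to $B_j(v)$.
\item Obtain $\cP_j$ by refining $\cP_{j-1}$ according to the pair $(A_j(v),B_j(v))$.
\end{enumerate}
\item If $x\ge1$, output the clusters of $\Peel(G_{\cP_t},\lambda(x+1))$.
\end{enumerate}
\end{algbox}

Along a path inside a part of $\cP_{j-1}$, the set $A_j$ only grows and $B_j$ only shrinks. By induction, every $\cP_j$ is convex.

\begin{claim}\label{cl:degree}
W.h.p., for $0\le j\le t$, every vertex has at most $\lambda/p_j$ predecessors and at most $\lambda/p_j$ successors in $G_{\cP_j}$. Moreover, $|A_j(v)|,|B_j(v)|\le2\lambda^2$ for all $v$ and $j\ge1$.
\end{claim}
\begin{proof}
For $j=0$ we have $n\le1/p_0$. Let $j\ge1$, and suppose that $v$ has more than $\lambda/p_j$ predecessors in $G_{\cP_{j-1}}$. W.h.p., one of the last $\lambda/p_j$ of them in the topological order is a pivot $y$. Then $y\in A_j(v)$, but $y\notin A_j(u)$ for every $u$ before $y$. So only these last predecessors can remain in the part of $v$. Also, $|A_j(v)|$ is binomial with mean at most $p_j\lambda/p_{j-1}=\lambda^2$, and a Chernoff bound applies. The argument for successors is symmetric.
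\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rebuild}]
\textbf{Work and Depth.} To list the sets $A_j(v)$, label the pivots by a random permutation, label the other vertices by $\infty$, and compute minimum labels in $G_{\cP_{j-1}}$ by Lemma~\ref{lem:implicit}. By Claim~\ref{cl:degree}, each member of $A_j(v)$ is the minimum with probability at least $1/(2\lambda^2)$. So $2\lambda^3$ repetitions reveal all of them w.h.p. The sets $B_j(v)$ are found in the reverse graph.

Step~2 takes $\Ot(m+\gamma nx)$ work and $\Ot(\gamma)$ depth. By Claim~\ref{cl:degree}, all vertices are peeled, so it returns a $(\lambda(x+1),\ell)$-cover of all of $G_{\cP_t}$. The size bounds follow from the claim and the definition of a cover.

\smallskip
\noindent\textbf{The Diameter Argument.} Fix a path $P$ of $G$ and one run. We cut $P$ into \emph{pieces}. The only piece of level $0$ is $P$, and a piece of level $j$ will lie in a part of $\cP_j$.

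Let $Q$ be a piece of level $j-1$. Let $\Rel(Q)$ be the set of vertices of its part that reach $Q$ or are reached from $Q$, and put $s(Q)=|\Rel(Q)|$. Call a vertex of $\Rel(Q)$ a \emph{bridge} if it does both, an \emph{ancestor} if it only reaches $Q$, and a \emph{descendant} otherwise.

If some bridge is a pivot of level $j$, then two edges of $E^+$ join the endpoints of $Q$, and we call $Q$ \emph{finished}. Otherwise, the \emph{children} of $Q$ are its nonempty intersections with the parts of $\cP_j$. By convexity they are subpaths, and they are pieces of level $j$. In this case each pivot in $\Rel(Q)$ changes the pair $(A_j,B_j)$ at most once along $Q$, and no other pivot changes it.

Condition on the earlier levels, and write $p=p_j$ and $s=s(Q)$. We have just seen that the expected number of cuts made in $Q$ is at most $ps$. So the number $g$ of children satisfies $\E[g]\le1+ps$. The sets $\Rel(Q')$ of the children are disjoint subsets of $\Rel(Q)$. Call their members \emph{survivors}, and let $s'\le s$ be their number. We show that
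\begin{equation}\label{eq:survive}
\E[s']\le5/p .
\end{equation}

If there are $b$ bridges, the expected number of surviving bridges is at most $b(1-p)^b\le1/p$. A surviving ancestor $u$ has the same pair $(A_j,B_j)$ as some vertex $v\in Q$ that $u$ reaches. For distinct ancestors $y$ and $u$, say that $y$ \emph{kills} $u$ if $u$ cannot survive when $y$ is a pivot. In every pair of ancestors, one kills the other:
\begin{itemize}
\item If $u$ reaches $y$, then $y\in B_j(u)\setminus B_j(v)$ for every $v\in Q$. So $y$ kills $u$.
\item Suppose that neither reaches the other. Each reaches a suffix of $Q$. Name them so that the suffix of $y$ contains that of $u$. Then $y\in A_j(v)\setminus A_j(u)$ for every $v\in Q$ that $u$ reaches. So $y$ kills $u$.
\end{itemize}
List the ancestors by increasing number of killers. The first $i$ of them have at least $\binom i2$ killers in total, so the $i$-th has at least $(i-1)/2$. The expected number of surviving ancestors is therefore at most $\sum_{i\ge0}(1-p)^{i/2}\le2/p$. The same bound holds for descendants, and~\eqref{eq:survive} follows.

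Two applications of the Cauchy--Schwarz inequality now give, with the sum taken over the children of $Q$,
\[
\E\Bigl[\sum_{Q'}\sqrt{s(Q')}\Bigr]\le\E\bigl[\sqrt{g\,s'}\bigr]\le\sqrt{(1+ps)\,\E[s']}\le\sqrt{s+5s}=\sqrt{6s}.
\]
Hence $\Phi_j=\sum_Q\sqrt{s(Q)}$, summed over the pieces of level $j$, satisfies $\E[\Phi_j]\le6^{j/2}\sqrt n$.

Count the cuts made at level $j$ only if $\cP_{j-1}$ satisfies the degree bounds of Claim~\ref{cl:degree}. This condition is determined before level $j$ is sampled, and w.h.p. all cuts are counted. Every vertex of $\Rel(Q)$ reaches the last vertex of $Q$ or is reached from its first vertex. So under this condition $s(Q)\le2\lambda/p_{j-1}=2\lambda^2/p_j$, and $p_js(Q)\le\lambda\sqrt{2p_j\,s(Q)}$. The expected number of counted cuts is thus at most
\[
\sum_{j=1}^t\lambda\sqrt{2p_j}\;\E[\Phi_{j-1}]\ \le\ t\lambda\,6^{t/2}\sqrt{\frac n{x+1}}\ =\ \kappa .
\]
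By Markov's inequality, it is at most $2\kappa$ with probability at least $1/2$. Fix one path for each reachable pair. W.h.p., for each of these paths, one of the $\lambda$ runs makes at most $2\kappa$ cuts.

In that run, $P$ is divided into at most $1+2\kappa$ subpaths, each of which is a finished piece or a piece of level $t$. A finished piece is crossed by two edges of $G^+$. A piece of level $t$ is crossed by fewer than $2\ell$ edges, using the cover from Step~2. If $x=0$ there are no pieces of level $t$, since $p_t=1$ and every vertex of a piece is a bridge. Including the edges between consecutive subpaths, the endpoints of $P$ are at distance at most $h(n,x)$ in $G^+$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tradeoff}]
Let $G$ be a sorted DAG. Put $x=\lfloor n/(\gamma d^2)\rfloor$ and $h=h(n,x)$. Then
\[
\gamma nx\le n^2/d^2\qquad\text{and}\qquad h\le d\cdot N^{o(1)},
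\]
where the second bound uses $n/(x+1)\le\gamma d^2$.

We construct an $(h,x)$-implicit shortcut of $G[I]$ for every node $I$ of the interval tree, from the leaves upward. A leaf needs no edges or clusters. The shortcuts of the two halves of $I$ together form a $(2h+1,x)$-implicit shortcut of $G[I]$. Lemma~\ref{lem:rebuild} replaces it by one of diameter at most $h(|I|,x)\le h$, and its size bounds do not accumulate from level to level. Each of the $O(\log N)$ levels takes $\Ot(m+\gamma nx)$ work and $\Ot(\gamma h)$ depth. At the root we apply Lemma~\ref{lem:implicit}.

This solves SSR on sorted DAGs with $\Ot(m+n^2/d^2)$ work and $d\cdot N^{o(1)}$ depth. Lemma~\ref{lem:transfer}, with $\alpha=0$ and $\rho=\Ot(1/d^2)$, extends the bound to general digraphs with work $\Ot(m+T/d^2)$. The two special cases are $d=1$ and $d=N/\sqrt m$.
\end{proof}

\end{document}
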